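\documentclass{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\dd}{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Exp}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\Cc}{C^{\infty}_{\mathrm{c}}}
\newcommand{\Cb}{C^{\infty}_{\mathrm{b}}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\hx}{\hat{x}}
\newcommand{\sk}{\vskip 3mm}

\newtheorem{defi}{Definition}[section]
\newtheorem{lem}[defi]{Lemma}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{theo}[defi]{Theorem}
\newtheorem{cor}[defi]{Corollary}
\theoremstyle{definition}
\newtheorem{rk}[defi]{Remark}

\title[$L^1$ stability of planar viscous shock waves]{Wasserstein dissipation and $L^1$ stability of planar viscous shock waves in several space dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

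\begin{abstract}
We consider a planar viscous shock wave of a scalar parabolic conservation law in $\R^d$, $d \geq 2$, and prove that every integrable perturbation with zero mass tends to $0$ in $L^1$. The perturbation may be large, the flux nonconvex, the shock sonic, and the viscosity nonlinear and anisotropic. This extends the one-dimensional theorem of Freist\"uhler and Serre to all dimensions. When the mass is not zero, we identify the displacement of the front. It is Gaussian for noncharacteristic shocks. For a generic sonic shock in the plane, it spreads like $t^{2/3}$ and has a $3/2$-stable profile. The proof rests on an exact identity: in quantile coordinates, the nonlinear part of the equation is a derivative of the dissipation density of a quadratic Wasserstein functional.
\end{abstract}

\maketitle

\section*{Introduction}

Let $d \geq 2$. Let $f : \R \to \R^d$ be a smooth flux, and let $A$ be a smooth function on $\R$ whose values are symmetric positive definite $d \times d$ matrices. This article deals with the viscous conservation law
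\begin{equation}\label{eq:pde}
  \partial_t u + \div f(u) = \div\big(A(u)\nabla u\big), \qquad t>0, \quad x = (z,y) \in \R \times \R^{d-1}.
\end{equation}

A {\em planar viscous shock wave} is a plane travelling wave joining two different constant states. After a rotation, an affine change of the unknown and a change of Galilean frame, one may assume that these states are $0$ and $1$, that $f(0)=f(1)=0$, and that the wave is a stationary solution $U(z)$. It then solves
\begin{equation}\label{eq:profile}
  A_{11}(U)U' = f_1(U), \qquad U(-\infty)=0, \quad U(+\infty)=1,
\end{equation}
which is possible exactly when $f_1>0$ on $(0,1)$. The shock is {\em noncharacteristic} if $f_1'(0) > 0 > f_1'(1)$, and {\em sonic} otherwise.

The flow of~\eqref{eq:pde} preserves the integral of $u-U$ and does not increase its $L^1$ norm. The natural stability problem is therefore to decide whether, for $u_0 - U \in L^1(\R^d)$,
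\begin{equation}\label{eq:question}
  \int_{\R^d}(u_0-U)\dd x = 0 \quad \Longrightarrow \quad \lim_{t \to +\infty}\|u_t-U\|_1 = 0.
\end{equation}
We prove that this holds for every planar viscous shock wave.

\sk
In one dimension, the study of this problem goes back to Il'in and Ole\u{\i}nik~\cite{io}. Osher and Ralston~\cite{or} treated initial conditions lying between two translates of $U$. Freist\"uhler and Serre~\cite{fs} proved~\eqref{eq:question} for a constant viscosity, with no restriction on the flux, the shock or the perturbation; see Serre~\cite{serre:survey} for a survey. These proofs use the integrability of the difference of two translates of $U$, which makes orbits relatively compact in $L^1$. When $d \geq 2$, this difference is not integrable, and perturbations escape to infinity along the front.

The multidimensional theory was started by Goodman~\cite{goodman} for weak shocks. The results closest to ours are due to Goodman and Miller~\cite{gm}, for $d=2$, and to Hoff and Zumbrun~\cite{hz}. They show that a {\em small and localized} perturbation of a {\em noncharacteristic} shock displaces the front according to a heat equation, and obtain decay rates. Large perturbations are studied in norms of $L^2$ type by Shi and Wang~\cite{sw} in the plane, and by Kang, Vasseur and Wang~\cite{kvw} and Kang and Oh~\cite{ko} when the variable $y$ is periodic. In the whole space, decay in $L^2$ does not settle~\eqref{eq:question}, since it also occurs when the mass is not zero. For the inviscid equation, $L^1$ stability is studied by Serre~\cite{serre:inviscid}, and the limit is in general a nonplanar shock. To our knowledge, the problem~\eqref{eq:question} has remained open for $d \geq 2$.

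\sk
In Section~\ref{s:lin}, we interpret the linearization of~\eqref{eq:pde} at $U$ as the Fokker-Planck equation of a diffusion process $(Z_t,Y_t)$ in $\R\times\R^{d-1}$. A coupling argument shows that this process forgets its initial condition. No spectral gap is used, so that sonic shocks need no special treatment.

Section~\ref{s:diss} compares the nonlinear and linear flows. We start from the idea that Jourdain and Reygner~\cite{jr} use to prove convergence to equilibrium on the line: regard monotone solutions as cumulative distribution functions, write the equation for their quantile functions, and compute exactly the dissipation of their Wasserstein distance (see also~\cite{bbl} for the contraction property). Their formula~\cite[Lemma~B.3]{jr}
\begin{equation}\label{eq:W2}
  \frac12 W_2^2(u,U) = \iint_{z<z'} \big([u(z)-U(z')]^+ + [U(z)-u(z')]^+\big)\dd z\dd z'
\end{equation}
has a right-hand side which makes sense for nonmonotone $u$. We integrate it in $y$ and call the result $\Phi$. This is still a Lyapunov functional when $d \geq 2$. The new observation, Proposition~\ref{prop:identity}, is that its dissipation density is also the whole nonlinear remainder of the equation for the quantiles. Consequently, the error made by linearizing the equation from time $s$ on is at most $C\Phi_s$ in a weak norm, {\em at all later times}. This estimate takes the place of compactness.

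Section~\ref{s:conv} contains the main results. Let $M$ be the mass of $u_0-U$, and let $\gamma_t$ be the density of $Y_t$. Theorem~\ref{theo:main} states that, for any $u_0 \in U+L^1(\R^d)$,
\begin{equation*}
  \lim_{t\to+\infty}\int_{\R^d} \big|u_t(z,y) - U\big(z+M\gamma_t(y)\big)\big|\dd z\dd y = 0.
\end{equation*}
The case $M=0$ is~\eqref{eq:question}. Theorem~\ref{theo:gauss} replaces $\gamma_t$ with an explicit Gaussian density for a class of shocks containing all the noncharacteristic ones. Thus the asymptotic profile found in~\cite{gm,hz} is valid in $L^1$ without smallness or localization. Theorem~\ref{theo:stable} shows that the picture changes for a generic sonic shock in the plane, where $\gamma_t$ is asymptotically a $3/2$-stable density of width $t^{2/3}$. Unlike~\cite{hz}, we do not obtain rates in $L^1$.

\subsection*{Notations}
A subscript $t$ denotes time, never a derivative. We write $f=(f_1,f_\perp)$, we call $e_1$ the unit vector in the direction of $z$, and we identify functions of $z$ with functions on $\R^d$. The function $\rho := U'$ is a positive probability density on $\R$. The spaces $\Cb$ and $\Cc$ consist of the smooth functions which are respectively bounded with all their derivatives, and compactly supported. For a finite signed measure $\mu$ on $\R^d$, $\|\mu\|_1$ is its total variation, $\tau_r\mu$ is its translate by $(0,r)$, and
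\begin{equation*}
  \|\mu\|_* := \sup\{\langle\mu,\varphi\rangle : \varphi\in\Cb(\R^d),\ \|\varphi\|_\infty+\|\nabla\varphi\|_\infty\leq1\}.
\end{equation*}
The positive constants $c$ and $C$ may change at each occurrence.

\subsection*{Assumptions}
The following conditions are always in force, and $U$ is a fixed solution to~\eqref{eq:profile}.
\begin{itemize}
  \item[(P)] The functions $f$ and $A$ are $C^\infty$, and $A(v)$ is symmetric positive definite for all $v\in\R$.
  \item[(E)] $f(0)=f(1)=0$, and $f_1>0$ on $(0,1)$.
\end{itemize}
The next two conditions are only used to identify the limit of $\gamma_t$.
\begin{itemize}
  \item[(G)] The function $f_\perp/f_1$ is square integrable on $(0,1)$.
  \item[(S)] $d=2$, $f_1'(0)>0$, $f_1'(1)=0$, $f_1''(1)>0$ and $f_2'(1)\neq0$.
\end{itemize}
Every noncharacteristic shock satisfies (G). An example of (S) is $f(v)=(v(1-v)^2,v(1-v))$.

\section{The flow and its linearization}\label{s:lin}

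\subsection{The nonlinear semigroup}
We use two classical facts of parabolic theory. First, for $u_0\in\Cb(\R^d)$, the equation~\eqref{eq:pde} has a unique solution $u_t = S_tu_0$ in $\Cb([0,+\infty)\times\R^d)$; see~\cite[Chapter~V]{lady}. The bounds are uniform in time by the maximum principle and the interior estimates.

Second, let $\bar A$ and $\bar b$ have entries in $\Cb([0,+\infty)\times\R^d)$, with $\bar A$ uniformly positive definite. Then the bounded solutions to
\begin{equation}\label{eq:FP}
  \partial_t w + \div(\bar b w) = \sum_{i,j}\partial_i\partial_j(\bar A_{ij}w)
\end{equation}
satisfy $w_t(x')=\int w_s(x)p(s,x;t,x')\dd x$, where $p$ is a transition probability density and, for $0<t-s\leq T$,
\begin{equation}\label{eq:gaussbound}
  p + \sqrt{t-s}\,\big(|\nabla_xp|+|\nabla_{x'}p|\big) \leq \frac{C_T}{(t-s)^{d/2}}\exp\left(-\frac{|x-x'|^2}{C_T(t-s)}\right);
\end{equation}
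see~\cite[Chapter~1]{friedman}.

\begin{lem}\label{lem:basic}
  Let $u_0,\tilde u_0\in\Cb(\R^d)$ and $w_t:=S_tu_0-S_t\tilde u_0$.
  \begin{enumerate}
    \item If $w_0\geq0$, then $w_t\geq0$ for all $t \geq 0$.
    \item If $w_0\in L^1$, then $\int w_t$ is constant, $\|w_t\|_1$ is nonincreasing, and $\sup_{t\geq1}\|\nabla w_t\|_1<+\infty$.
    \item If $w_0\in\Cc$, then $w$ and its derivatives decay faster than any exponential as $|x|\to+\infty$, locally uniformly in time.
  \end{enumerate}
\end{lem}
\begin{proof}
  The function $w$ solves~\eqref{eq:FP} with $\bar A=\int_0^1A(\tilde u+\theta w)\dd\theta$ and $\bar b=\int_0^1f'(\tilde u+\theta w)\dd\theta$. The first two points and the decay of $w$ follow from the representation by $p$ and from~\eqref{eq:gaussbound}. The decay of the derivatives follows by interpolation with the bounded derivatives of higher order.
\end{proof}

By the second point, $S_t$ extends by continuity to a semigroup of contractions of $U+L^1(\R^d)$, which preserves the {\em mass} $M(u_0):=\int(u_0-U)\dd x$. This is the meaning of a solution for general data.

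\subsection{The linearized diffusion process}
The linearization of~\eqref{eq:pde} at $U$ is the equation~\eqref{eq:FP} with $\bar A=A(U)$ and $\bar b=f'(U)$. It is associated with the generator
\begin{equation*}
  \cL\varphi := A(U):\nabla^2\varphi+f'(U)\cdot\nabla\varphi
\end{equation*}
of the process $X_t=(Z_t,Y_t)$ solving
\begin{equation}\label{eq:sde}
  \left\{\begin{aligned}
    \dd Z_t &= f_1'\,\dd t+\sqrt{2A_{11}}\,\dd W^1_t,\\
    \dd Y_t &= f_\perp'\,\dd t+\sqrt{2/A_{11}}\,A_{\perp1}\,\dd W^1_t+\sqrt{2A^\flat}\,\dd W^\perp_t.
  \end{aligned}\right.
\end{equation}
Here $(W^1,W^\perp)$ is a Brownian motion in $\R^d$, the matrix $A^\flat:=A_{\perp\perp}-A_{\perp1}A_{1\perp}/A_{11}$ is positive definite, and all coefficients are evaluated at $U(Z_t)$. We denote by $P_t$ the Markov semigroup and by $P_t^*$ its action on measures. When $X_0=0$, we denote by $\Gamma_t$ the density of $X_t$ and by $\gamma_t$ the density of $Y_t$.

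For $t\geq1$, \eqref{eq:gaussbound} gives $\|\nabla\Gamma_t\|_1\leq C$ and $\|\nabla P_t\varphi\|_\infty\leq C\|\varphi\|_\infty$. For $t\leq1$, the solution to~\eqref{eq:sde} is Lipschitz continuous in mean with respect to its starting point. Hence
\begin{equation}\label{eq:grad}
  \forall t\geq0,\qquad \|\nabla P_t\varphi\|_\infty\leq C_0\big(\|\varphi\|_\infty+\|\nabla\varphi\|_\infty\big),
\end{equation}
where $C_0 \geq 1$ only depends on $f$ and $A$.

By~\eqref{eq:profile}, $Z$ is a diffusion process with generator $\rho^{-1}\partial_z(f_1(U)\partial_z)$. Its scale density $1/f_1(U)$ is bounded from below and its speed density is $\rho$, so it is positive recurrent. Therefore it satisfies the ergodic theorem, and the law of $Z_t$ converges to $\rho$ in total variation from any starting point~\cite[Sections~V.53 and~V.54]{rw}.

Conditionally on $W^1$, the path of $Z$ is known, $Y$ has independent increments, and $Y_t$ is Gaussian with covariance at least $ct$ times the identity. As a consequence, for all $x \in \R^d$, $r \in \R^{d-1}$ and $t>0$,
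\begin{equation}\label{eq:transl}
  \|\tau_rP_t^*\delta_x-P_t^*\delta_x\|_1\leq \frac{C|r|}{\sqrt t},\qquad \|\gamma_t\|_\infty\leq Ct^{-(d-1)/2}.
\end{equation}

\begin{prop}\label{prop:lin}
  For every finite signed measure $\mu$ on $\R^d$ and every $s\geq0$, the three quantities
  \begin{equation*}
    \|P_t^*\mu-\mu(\R^d)\Gamma_t\|_1,\qquad \|\Gamma_{t+s}-\Gamma_t\|_1,\qquad \|\Gamma_t-\rho\otimes\gamma_t\|_1
  \end{equation*}
  tend to $0$ as $t\to+\infty$.
\end{prop}
\begin{proof}
  Take independent solutions $X$ and $X'$ to~\eqref{eq:sde}, started at $x$ and $0$, and let $T$ be the first time at which $Z=Z'$. For any starting points, $\Pr(Z_t<Z'_t)\to1/2$, so that $\Pr(T=+\infty)\leq1/2$. The Markov property then gives $\Pr(T=+\infty)\leq\Pr(T>t)/2$ for all $t$, hence $T$ is almost surely finite. By the strong Markov property and~\eqref{eq:transl},
  \begin{equation*}
    \|P_t^*\delta_x-\Gamma_t\|_1\leq2\Pr(T>t/2)+\Exp\left[2\wedge\frac{C|Y_T-Y'_T|}{\sqrt t}\right]\longrightarrow0.
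  \end{equation*}
  Integrating in $x$ proves the first assertion. The second one is the case $\mu=\Gamma_s$.

  Now let $X_0=0$. Conditioning on $W^1$ and $Y_{t+s}-Y_t$, we see that the laws of $(Z_{t+s},Y_{t+s})$ and $(Z_{t+s},Y_t)$ are at distance at most $C\Exp|Y_{t+s}-Y_t|/\sqrt t\leq C(1+s)/\sqrt t$. The same bound follows for $\|\gamma_{t+s}-\gamma_t\|_1$. Let $\epsilon_s(z)$ be the total variation distance between $\rho$ and the law of $Z_s$ started at $z$. By the Markov property, the law of $(Z_{t+s},Y_t)$ is at distance at most $\Exp[\epsilon_s(Z_t)]$ from $\rho\otimes\gamma_t$. Thus
  \begin{equation*}
    \limsup_{t\to+\infty}\|\Gamma_{t+s}-\rho\otimes\gamma_{t+s}\|_1\leq\int_\R\epsilon_s(z)\rho(z)\dd z.
  \end{equation*}
  The left-hand side does not depend on $s$, and the right-hand side vanishes as $s\to+\infty$.
\end{proof}

\section{Dissipation of the Wasserstein functional}\label{s:diss}

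We call an initial condition $u_0$ {\em confined} if $u_0-U\in\Cc(\R^d)$ and $0<u_0<1$. In this section $u_0$ is confined, $u_t:=S_tu_0$ and $w_t:=u_t-U$. We compute the derivative of the Wasserstein functional, use it to control the linearization error, and prove that the functional tends to $0$.

\subsection{Derivative of the functional}
There exists $K>0$ such that $U(z-K)\leq u_0(z,y)\leq U(z+K)$, and by Lemma~\ref{lem:basic} these inequalities persist in time. We may therefore define a smooth function $\sigma$, the {\em local shift}, by
\begin{equation*}
  u_t(x)=U(\hx),\qquad \hx:=x+\sigma_t(x)e_1,\qquad |\sigma_t(x)|\leq K.
\end{equation*}
Equivalently, $w_t(x)=\int_0^{\sigma_t(x)}\rho(z+r)\dd r$. The ratio $\rho'/\rho=(f_1/A_{11})'(U)$ is bounded, so $1/\rho$ grows at most exponentially. By the last point of Lemma~\ref{lem:basic}, $\sigma$ and its derivatives decay faster than any exponential, locally uniformly in time. This justifies the differentiations under the integral sign and the integrations by parts below.

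Let us define
\begin{equation*}
  \Phi_t:=\int_{\R^d}\int_0^{\sigma_t(x)}r\rho(z+r)\dd r\dd x \geq 0.
\end{equation*}
The inner integral equals $\int_0^{+\infty}([u_t(x)-U(z+r)]^++[U(z-r)-u_t(x)]^+)\dd r$. Hence $\Phi_t$ is the integral in $y$ of the right-hand side of~\eqref{eq:W2} for $u=u_t(\cdot,y)$.

We also introduce the functions of $z$
\begin{equation*}
  B:=\rho A(U),\qquad F:=f(U)-Be_1.
\end{equation*}
The profile equation~\eqref{eq:profile} says that $F_1=0$. Since $\nabla u=\rho(\hx)(e_1+\nabla\sigma)$, the total flux is $f(u)-A(u)\nabla u=F(\hx)-B(\hx)\nabla\sigma$, and~\eqref{eq:pde} becomes
\begin{equation}\label{eq:sigma}
  \rho(\hx)\partial_t\sigma=-F'(\hx)\cdot\nabla\sigma+\div\big(B(\hx)\nabla\sigma\big).
\end{equation}

\begin{lem}\label{lem:diss}
  Let $q_t(x):=B(\hx)\nabla\sigma_t(x)\cdot\nabla\sigma_t(x)\geq0$. Then
  \begin{equation*}
    \frac{\dd}{\dd t}\Phi_t=-\int_{\R^d}q_t(x)\dd x.
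  \end{equation*}
\end{lem}
\begin{proof}
  Multiply~\eqref{eq:sigma} by $\sigma$ and integrate. The left-hand side gives the derivative of $\Phi_t$, and the last term gives $-\int q_t$. Since $F_1=0$, the remaining term $\sigma F'(\hx)\cdot\nabla\sigma$ is the divergence of $\int_0^\sigma rF'(z+r)\dd r$.
\end{proof}

For monotone solutions on the line, the change of variable $v=u_t(z)$ turns Lemma~\ref{lem:diss} into the formula of~\cite[Proposition~2.3]{jr} for the quadratic distance to $U$.

\subsection{Linearization over an infinite time interval}
Let $m_t$ be the finite signed measure on $\R^d$ defined by
\begin{equation*}
  \langle m_t,\varphi\rangle:=\int_{\R^d}\int_0^{\sigma_t(x)}(\rho\varphi)(x+re_1)\dd r\dd x.
\end{equation*}
When $u_t(\cdot,y)$ is increasing, the density of $m_t$ in the variables $(v,y)=(U(z),y)$ is the difference of quantiles $U^{-1}(v)-u_t(\cdot,y)^{-1}(v)$. We shall not need monotonicity. Replacing $\varphi(x+re_1)$ with $\varphi(x)$ in the definition gives $\langle w_t,\varphi\rangle$, so that
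\begin{equation}\label{eq:mw}
  |\langle m_t-w_t,\varphi\rangle|\leq\|\partial_z\varphi\|_\infty\Phi_t.
\end{equation}

\begin{prop}\label{prop:identity}
  For all $T>0$ and $\varphi\in\Cb([0,T]\times\R^d)$,
  \begin{equation*}
    \frac{\dd}{\dd t}\langle m_t,\varphi_t\rangle=\langle m_t,(\partial_t+\cL)\varphi_t\rangle-\int_{\R^d}(\partial_z\varphi_t)(\hx)\,q_t(x)\dd x.
  \end{equation*}
\end{prop}
\begin{proof}
  By the definition of $m_t$,
  \begin{equation*}
    \frac{\dd}{\dd t}\langle m_t,\varphi_t\rangle=\langle m_t,\partial_t\varphi_t\rangle+\int_{\R^d}\varphi_t(\hx)\rho(\hx)\partial_t\sigma\,\dd x.
  \end{equation*}
  We omit the time index. The gradient of $x\mapsto\varphi(\hx)$ is $(\nabla\varphi)(\hx)+(\partial_z\varphi)(\hx)\nabla\sigma$. Therefore, by~\eqref{eq:sigma} and the symmetry of $B$, the last integral equals
  \begin{equation*}
    -\int_{\R^d}V(\hx)\cdot\nabla\sigma\,\dd x-\int_{\R^d}(\partial_z\varphi)(\hx)q(x)\dd x,\qquad V:=\varphi F'+B\nabla\varphi.
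  \end{equation*}
  To compute the first term, we integrate over $\R^d$ the identity
  \begin{equation*}
    \div\left(\int_0^{\sigma(x)}V(x+re_1)\dd r\right)=V(\hx)\cdot\nabla\sigma(x)+\int_0^{\sigma(x)}(\div V)(x+re_1)\dd r.
  \end{equation*}
  Since $F_1=0$ and $F'+B'e_1=\rho f'(U)$, we have
  \begin{equation*}
    \div V=F'\cdot\nabla\varphi+B'e_1\cdot\nabla\varphi+B:\nabla^2\varphi=\rho\cL\varphi.
  \end{equation*}
  It follows that $-\int V(\hx)\cdot\nabla\sigma\,\dd x=\langle m,\cL\varphi\rangle$.
\end{proof}

\begin{cor}\label{cor:lin}
  For all $0\leq s\leq t$,
  \begin{align}
    \|m_t-P^*_{t-s}m_s\|_*&\leq C_0(\Phi_s-\Phi_t),\label{eq:linm}\\
    \|w_t-P^*_{t-s}w_s\|_*&\leq2C_0\Phi_s.\label{eq:linw}
  \end{align}
\end{cor}
\begin{proof}
  Let $\varphi\in\Cb(\R^d)$ with $\|\varphi\|_\infty+\|\nabla\varphi\|_\infty\leq1$. Apply Proposition~\ref{prop:identity} to $\varphi_{t'}:=P_{t-t'}\varphi$ and integrate over $t'\in[s,t]$. The linear term vanishes. By~\eqref{eq:grad} and Lemma~\ref{lem:diss}, the other term is bounded by $C_0(\Phi_s-\Phi_t)$, which proves~\eqref{eq:linm}. By~\eqref{eq:mw}, replacing $m$ with $w$ at both ends of the interval costs at most $C_0(\Phi_s+\Phi_t)$.
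\end{proof}

\begin{rk}
  Shifting the profile in order to follow the front is a classical device~\cite{goodman,hz}. Using the value of the solution as a variable is the principle of kinetic formulations~\cite{lpt}, and entropies built from an ordered family of stationary solutions appear in~\cite{ap}. The point of Proposition~\ref{prop:identity} is that the remainder is the same function $q_t$ as in Lemma~\ref{lem:diss}. It is therefore integrable in time, whatever the size of the perturbation and its rate of decay.
\end{rk}

\subsection{Limit of the functional}
We first check that the perturbation stays near the front.

\begin{lem}\label{lem:tight}
  We have $\displaystyle\lim_{R\to+\infty}\limsup_{t\to+\infty}\int_{\{|z|>R\}}|w_t|\dd x=0$.
\end{lem}
\begin{proof}
  Let $\zeta\in\Cc(\R^d)$ take its values in $[0,1]$ and equal $1$ on the support of $w_0$. Then $u_0$ lies between the confined functions $U(z\pm K\zeta(x))$. By comparison, it is enough to treat the case where $w_0$ has a constant sign. We assume $w_0\geq0$, the other case being identical. Then $\sigma_t\geq0$ and $m_t$ is a nonnegative measure of mass $M=M(u_0)$.

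  For $R\geq1$, let $\theta_R(z):=\theta(z/R)$, where $\theta:\R\to[0,1]$ is smooth, vanishes on $[-1,1]$ and equals $1$ outside $[-2,2]$. By~\eqref{eq:linm},
  \begin{equation*}
    \int_{\{|z|>2R+K\}}w_t\,\dd x\leq\langle m_t,\theta_R\rangle\leq\langle m_s,P_{t-s}\theta_R\rangle+C(\Phi_s-\Phi_t).
  \end{equation*}
  As $t\to+\infty$, the first term on the right tends to $M\int\theta_R\rho\,\dd z$. Since $\Phi$ is nonincreasing and nonnegative, the second term vanishes when $t\to+\infty$ and then $s\to+\infty$. We conclude by letting $R\to+\infty$.
\end{proof}

\begin{prop}\label{prop:phi}
  We have $\lim_{t\to+\infty}\Phi_t=0$.
\end{prop}
\begin{proof}
  Let $R>0$ and $\Omega_R:=[-R,R]\times\R^{d-1}$. From the definition of $\Phi_t$,
  \begin{equation}\label{eq:split}
    \Phi_t\leq K\int_{\{|z|>R\}}|w_t|\dd x+\|\rho\|_\infty\int_{\Omega_R}\sigma_t^2\,\dd x.
  \end{equation}
  On $\Omega_R$ we have $|\sigma_t|\leq C_R|w_t|$ and $|\nabla\sigma_t|^2\leq C_Rq_t$. Divide $\Omega_R$ into boxes $Q$ which are products of $[-R,R]$ with cubes of side $L$. The Poincar\'e inequality in $Q$ reads
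  \begin{equation*}
    \int_Q\sigma_t^2\leq C_{R,L}\int_Q|\nabla\sigma_t|^2+\frac1{2RL^{d-1}}\left(\int_Q\sigma_t\right)^2.
  \end{equation*}
  Summing over the boxes and using $\|w_t\|_1\leq\|w_0\|_1$, we get
  \begin{equation*}
    \int_{\Omega_R}\sigma_t^2\,\dd x\leq C_{R,L}\int_{\R^d}q_t\,\dd x+\frac{C_R\|w_0\|_1^2}{L^{d-1}}.
  \end{equation*}
  By Lemma~\ref{lem:diss}, $\int q_t\,\dd x\to0$ along some sequence of times tending to $+\infty$. As $L$ is arbitrary and $d\geq2$, the last term of~\eqref{eq:split} tends to $0$ along this sequence, for every $R$. Lemma~\ref{lem:tight} and the monotonicity of $\Phi$ complete the proof.
\end{proof}

\section{Convergence to the shock wave}\label{s:conv}

The stability theorem is proved in Subsection~\ref{ss:main}. Subsections~\ref{ss:gauss} and~\ref{ss:stable} describe the displacement of the front under the conditions (G) and (S).

\subsection{Stability in $L^1$}\label{ss:main}
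To reach initial conditions that leave the interval $[0,1]$, we need the following lemma. As in Freist\"uhler and Serre~\cite{fs}, it is deduced from the stability of constant states.

\begin{lem}\label{lem:over}
  If $u_0-U\in\Cc(\R^d)$, then $\|[S_tu_0-1]^+\|_1+\|[-S_tu_0]^+\|_1\to0$ as $t\to+\infty$.
\end{lem}

The proof is given in Appendix~\ref{app:over}. Our main result follows.

\begin{theo}\label{theo:main}
  Let $d\geq2$ and assume (P) and (E). Let $u_0\in U+L^1(\R^d)$ have mass $M$. Then
  \begin{equation}\label{eq:main}
    \lim_{t\to+\infty}\|S_tu_0-U-M\Gamma_t\|_1=0,\qquad\lim_{t\to+\infty}\big\|S_tu_0-U\big(z+M\gamma_t(y)\big)\big\|_1=0.
  \end{equation}
  In particular, \eqref{eq:question} holds. More generally, for all $u_0,\tilde u_0\in U+L^1(\R^d)$,
  \begin{equation*}
    \lim_{t\to+\infty}\|S_tu_0-S_t\tilde u_0\|_1=\left|\int_{\R^d}(u_0-\tilde u_0)\dd x\right|.
  \end{equation*}
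\end{theo}
\begin{proof}
  Let $\Lambda(u_0):=\limsup_{t\to+\infty}\|S_tu_0-U-M(u_0)\Gamma_t\|_1$. By the contraction property, $\Lambda$ is $2$-Lipschitz continuous on $U+L^1$. By the conservation of mass and Proposition~\ref{prop:lin}, $\Lambda(S_Tu_0)=\Lambda(u_0)$ for all $T\geq0$. We show that $\Lambda$ vanishes on larger and larger sets.

  \sk
  {\bf Step 1.} Let $u_0$ be confined, and $h_t:=w_t-M\Gamma_t$. For fixed $s$, \eqref{eq:linw} gives
  \begin{equation*}
    \|h_t\|_*\leq2C_0\Phi_s+\|P^*_{t-s}(w_s-M\Gamma_s)\|_1.
  \end{equation*}
  Since $w_s-M\Gamma_s$ has zero integral, the last term vanishes as $t\to+\infty$ by Proposition~\ref{prop:lin}. Letting $s\to+\infty$ and using Proposition~\ref{prop:phi}, we obtain $\|h_t\|_*\to0$.

  Comparing $h_t$ with its convolution by a mollifier of radius $\epsilon\in(0,1)$ yields
  \begin{equation*}
    \|h_t\|_1\leq\epsilon\|\nabla h_t\|_1+C\epsilon^{-1}\|h_t\|_*.
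  \end{equation*}
  Both $\|\nabla w_t\|_1$ and $\|\nabla\Gamma_t\|_1$ are bounded for $t\geq1$. Therefore $\Lambda(u_0)=0$.

  \sk
  {\bf Step 2.} Let $u_0\in U+L^1$ with $0\leq u_0\leq1$. The functions $U+(1-1/n)\mathbf{1}_{\{|x|\leq n\}}(u_0-U)$ converge to $u_0$ in the $L^1$ distance, and each of them stays away from $0$ and $1$ on bounded sets. Mollifying its difference with $U$ at a small enough scale produces a confined function. So $u_0$ is a limit of confined functions, and $\Lambda(u_0)=0$.

  \sk
  {\bf Step 3.} Let $u_0\in U+\Cc$. The function $(S_Tu_0\vee0)\wedge1$ is covered by Step~2, hence
  \begin{equation*}
    \Lambda(u_0)=\Lambda(S_Tu_0)\leq2\|[S_Tu_0-1]^+\|_1+2\|[-S_Tu_0]^+\|_1.
  \end{equation*}
  By Lemma~\ref{lem:over}, $\Lambda(u_0)=0$. By density, $\Lambda$ vanishes on $U+L^1$. This proves the first limit in~\eqref{eq:main}, and the last assertion of the theorem since $\|\Gamma_t\|_1=1$.

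  \sk
  {\bf Step 4.} By Proposition~\ref{prop:lin}, $\Gamma_t$ may be replaced with $\rho\otimes\gamma_t$ in the first limit. Moreover $\rho'\in L^1(\R)$, and Taylor's formula gives
  \begin{equation*}
    \big\|U\big(z+M\gamma_t(y)\big)-U-M\rho\otimes\gamma_t\big\|_1\leq\frac{M^2}2\|\rho'\|_{L^1(\R)}\int_{\R^{d-1}}\gamma_t^2\,\dd y.
  \end{equation*}
  The right-hand side tends to $0$ by~\eqref{eq:transl}, which proves the second limit.
\end{proof}

Since $\int_\R|U(z+r)-U(z+r')|\dd z=|r-r'|$, one can replace $\gamma_t$ in~\eqref{eq:main} with any function $\tilde\gamma_t$ such that $\|\gamma_t-\tilde\gamma_t\|_1\to0$. Describing the front thus amounts to proving a limit theorem for $Y_t$ in total variation.

\subsection{Diffusive spreading}\label{ss:gauss}
For $k\in\R^{d-1}$ and $v\in(0,1)$, let $n_k(v):=(-k\cdot f_\perp(v)/f_1(v),k)\in\R^d$. Under (G), the formula
\begin{equation*}
  Dk\cdot k:=\int_0^1A(v)n_k(v)\cdot n_k(v)\dd v
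\end{equation*}
defines a symmetric positive definite matrix $D$.

\begin{theo}\label{theo:gauss}
  Assume (G), and let $G_t$ be the centered Gaussian density on $\R^{d-1}$ with covariance $2tD$. Then, for all $u_0\in U+L^1(\R^d)$ with mass $M$,
  \begin{equation*}
    \lim_{t\to+\infty}\big\|S_tu_0-U\big(z+MG_t(y)\big)\big\|_1=0.
  \end{equation*}
\end{theo}
\begin{proof}
  Let $\chi(z):=-\int_0^zf_\perp(U)/f_1(U)$. Then $\cL\chi=\rho^{-1}(f_1(U)\chi')'=-f_\perp'(U)$. Therefore $k\cdot(Y_t+\chi(Z_t))$ is a continuous local martingale, with quadratic variation
  \begin{equation*}
    2\int_0^t(An_k\cdot n_k)(U(Z_s))\dd s.
  \end{equation*}
  By the ergodic theorem, this quantity divided by $t$ converges almost surely to $2Dk\cdot k$. Since the family $\chi(Z_t)$ is tight, the martingale central limit theorem shows that $Y_t/\sqrt t$ converges in law to $G_1$. By~\eqref{eq:transl}, the densities of these variables are equicontinuous in $L^1$ under translations. By the Kolmogorov-Riesz criterion, they converge in $L^1$. Hence $\|\gamma_t-G_t\|_1\to0$, and Theorem~\ref{theo:main} gives the result.
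\end{proof}

\subsection{Anomalous spreading along a sonic shock}\label{ss:stable}
Under (S), set
\begin{equation*}
  a:=A_{11}(1),\qquad b:=f_2'(1),\qquad\kappa:=f_1''(1)/2.
\end{equation*}
Let $H$ be the probability density on $\R$ defined by
\begin{equation*}
  \int_\R e^{iky}H(y)\dd y=e^{\lambda(k)},\qquad\lambda(k):=\frac{\sqrt a}\kappa(-ibk)^{3/2},
\end{equation*}
with the principal branch of the power. It is a totally skewed stable density of index $3/2$.

\begin{prop}\label{prop:stable}
  Under (S), the density of $Y_t/t^{2/3}$ converges to $H$ in $L^1(\R)$.
\end{prop}

This is proved in Appendix~\ref{app:stable}. Together with Theorem~\ref{theo:main}, it gives the following result.

\begin{theo}\label{theo:stable}
  Assume (S). Then, for all $u_0\in U+L^1(\R^2)$ with mass $M$,
  \begin{equation*}
    \lim_{t\to+\infty}\big\|S_tu_0-U\big(z+Mt^{-2/3}H(t^{-2/3}y)\big)\big\|_1=0.
  \end{equation*}
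\end{theo}

\begin{rk}
  The exponent comes from the long excursions of $Z$ on the sonic side of the shock, during which $Y$ moves at a speed close to $b$. Stable limits of this kind are known for additive functionals of diffusion processes with a heavy-tailed invariant law; see Lebeau and Puel~\cite{lp}, Fournier and Tardif~\cite{ft} and B\'ethencourt~\cite{beth}. We give a direct proof, because we need the convergence in total variation.
\end{rk}

\appendix

\section{Proof of Lemma~\ref{lem:over}}\label{app:over}

We first prove that constant states are stable, by a standard argument (compare~\cite{ez}). Let $v\in\R$, let $h_0\in\Cc(\R^d)$ have zero integral, and let $h_t:=S_t(v+h_0)-v$. We claim that $\|h_t\|_1\to0$.

The energy estimate gives $\frac{\dd}{\dd t}\|h_t\|_2^2\leq-c\|\nabla h_t\|_2^2$. Together with the Nash inequality $\|h\|_2^{2+4/d}\leq C\|\nabla h\|_2^2\|h\|_1^{4/d}$ and the bound $\|h_t\|_1\leq\|h_0\|_1$, it yields
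\begin{equation}\label{eq:nash}
  \|h_t\|_2^2\leq C(1+t)^{-d/2},\qquad\int_0^{+\infty}\|\nabla h_t\|_2^2\,\dd t<+\infty.
\end{equation}
Write the equation in the form $\partial_th+f'(v)\cdot\nabla h-A(v):\nabla^2h=\div J$, where
\begin{equation*}
  J:=\big(A(v+h)-A(v)\big)\nabla h-\big(f(v+h)-f(v)-f'(v)h\big).
\end{equation*}
As $h$ is bounded, $|J|\leq C(h^2+|\nabla h|^2)$. The fundamental solution of the constant coefficient operator is a Gaussian density, whose gradient has $L^1$ norm $Ct^{-1/2}$. Since $h_0$ has compact support and zero integral, Duhamel's formula gives
\begin{equation*}
  \|h_t\|_1\leq\frac C{\sqrt t}+C\int_0^t\frac{\|J_s\|_1}{\sqrt{t-s}}\dd s.
\end{equation*}
We average over $t\in[0,T]$, and use the monotonicity of $\|h_t\|_1$, the estimates~\eqref{eq:nash} and the fact that $d\geq2$:
\begin{equation*}
  \|h_T\|_1\leq\frac C{\sqrt T}\left(1+\int_0^T\|J_s\|_1\dd s\right)\leq\frac{C\log(2+T)}{\sqrt T}.
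\end{equation*}
This proves the claim.

Now let $u_0-U\in\Cc$. Choose a nonnegative $\theta_1\in\Cc$ with $\theta_1\geq|u_0-U|$. Since $1-U$ has an infinite integral, there exists $\theta_2\in\Cc$ with $0\leq\theta_2\leq1-U$ and $\int\theta_2=\int\theta_1$. Then $u_0\leq1+\theta_1-\theta_2$. By comparison and the claim with $v=1$, we get $\|[S_tu_0-1]^+\|_1\to0$. In the same way, $u_0\geq\theta_3-\theta_1$ for some $\theta_3\in\Cc$ with $0\leq\theta_3\leq U$ and $\int\theta_3=\int\theta_1$. The claim with $v=0$ gives $\|[-S_tu_0]^+\|_1\to0$. \qed

\section{Proof of Proposition~\ref{prop:stable}}\label{app:stable}

We assume (S). By the Kolmogorov-Riesz criterion, Proposition~\ref{prop:stable} follows from Lemmas~\ref{lem:weak} and~\ref{lem:equi} below.

By~\eqref{eq:profile}, the derivative of $1/(1-U)$ tends to $\kappa/a$ at $+\infty$. Therefore, as $z\to+\infty$,
\begin{equation}\label{eq:tails}
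  1-U\sim\frac a{\kappa z},\qquad\rho\sim\frac a{\kappa z^2},\qquad f_1'(U)\sim-\frac{2a}z,\qquad B'=O(z^{-3}).
\end{equation}
As $z\to-\infty$, $\rho$ and $B'$ decay exponentially and $U/f_1(U)$ stays bounded. Let $T_R$ be the hitting time of $R$ by $Z$. When $Z_0=z$, its expectation is $\int_z^RU/f_1(U)$ if $z<R$, and $\int_R^z(1-U)/f_1(U)$ if $z>R$. Hence
\begin{equation}\label{eq:hit}
  \Exp_z[T_0]\leq C(1+z^2)\quad\text{for $z\in\R$},\qquad\Exp_0[T_R]\leq CR^3\quad\text{for $R\geq1$},
\end{equation}
where $\Exp_z$ refers to the starting point $(z,0)$.

\subsection{Convergence in law}

\begin{lem}\label{lem:weak}
  For all $\theta\in\R$, $\Exp_0[\exp(i\theta Y_t/t^{2/3})]\to e^{\lambda(\theta)}$ as $t\to+\infty$.
\end{lem}
\begin{proof}
  By conjugation, we may assume $\theta>0$. For $k>0$, let $g_k(z):=\Exp_z[\exp(ikY_{T_0})]$. The coefficients of~\eqref{eq:sde} are bounded, so~\eqref{eq:hit} gives
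  \begin{equation}\label{eq:gk}
    |g_k|\leq1,\qquad|g_k(z)-1|\leq k\Exp_z|Y_{T_0}|\leq Ck(1+z^2).
  \end{equation}
  The function $e^{iky}g_k(z)$ is continuous, and $\cL$-harmonic outside $\{z=0\}$. Thus $g_k(0)=1$ and, on each half-line,
  \begin{equation}\label{eq:ode}
    A_{11}g_k''+(f_1'+2ikA_{12})g_k'+(ikf_2'-k^2A_{22})g_k=0,
  \end{equation}
  the coefficients being evaluated at $U(z)$. In particular, $g_k'$ is bounded and has one-sided limits at $0$. We define
  \begin{equation*}
    \psi(k):=f_1(U(0))\big(g_k'(0^+)-g_k'(0^-)\big).
  \end{equation*}

  \sk
  {\bf Step 1.} We prove that $\psi(k)\sim\lambda(k)$ as $k\to0$. Multiply~\eqref{eq:ode} by $\rho$ and integrate over both half-lines. Since $\rho A_{11}g_k''+\rho f_1'g_k'=(f_1(U)g_k')'$ and $\int\rho f_2'(U)=f_2(1)-f_2(0)=0$, we obtain
  \begin{equation}\label{eq:psi}
    \psi(k)=ik\int_\R\big(\rho f_2'(U)-2B_{12}'\big)(g_k-1)\dd z+O(k^2).
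  \end{equation}
  By~\eqref{eq:gk}, the negative half-line also contributes $O(k^2)$.

  For $\xi>0$, let $\phi_k(\xi):=g_k(\xi/\sqrt k)$. By~\eqref{eq:tails} and~\eqref{eq:ode}, these bounded functions solve linear equations whose coefficients converge, locally uniformly on $(0,+\infty)$, to those of
  \begin{equation*}
    \phi''-\frac2\xi\phi'=\mu^2\phi,\qquad\mu:=(-ib/a)^{1/2},\quad\operatorname{Re}\mu>0.
  \end{equation*}
  The solutions to this equation are spanned by $(1\pm\mu\xi)e^{\mp\mu\xi}$. By~\eqref{eq:gk}, any limit point of $\phi_k$ is bounded and tends to $1$ at $0$. Therefore $\phi_k(\xi)\to\phi(\xi):=(1+\mu\xi)e^{-\mu\xi}$.

  At $z=\xi/\sqrt k$, the integrand of~\eqref{eq:psi} is bounded by $Ck(1\wedge\xi^{-2})$. By dominated convergence and an integration by parts,
  \begin{equation*}
    \lim_{k\to0}\frac{\psi(k)}{k^{3/2}}=\frac{iab}\kappa\int_0^{+\infty}\frac{\phi(\xi)-1}{\xi^2}\dd\xi=\frac{iab}\kappa\int_0^{+\infty}\frac{\phi'(\xi)}\xi\dd\xi=-\frac{iab\mu}\kappa=\lambda(1).
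  \end{equation*}

  \sk
  {\bf Step 2.} Let $\ell_s$ be the semimartingale local time of $Z$ at $0$, divided by $2f_1(U(0))$. Since $-\int\operatorname{sgn}(z)f_1'(U)\rho\,\dd z=2f_1(U(0))$, Tanaka's formula and the ergodic theorem show that $\ell_t/t\to1$ in probability. By~\eqref{eq:ode} and the It\^o-Tanaka formula,
  \begin{equation*}
    N_s:=g_k(Z_s)\exp\big(ikY_s-\psi(k)\ell_s\big)
  \end{equation*}
  is a local martingale with $N_0=1$. Take $k=\theta t^{-2/3}$, so that $t\psi(k)\to\lambda(\theta)$, and let $T:=t\wedge\inf\{s:\ell_s\geq2t\}$. Up to time $T$, $N$ is bounded uniformly in $t \geq 1$, hence $\Exp_0[N_T]=1$. Besides, $\Pr(T=t)\to1$, and $g_k(Z_t)\to1$ in probability by~\eqref{eq:gk} and the tightness of $Z_t$. We conclude that $e^{-\lambda(\theta)}\Exp_0[e^{ikY_t}]\to1$.
\end{proof}

\subsection{Equicontinuity}

\begin{lem}\label{lem:equi}
  For all $\epsilon\in(0,1)$,
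  \begin{equation*}
    \limsup_{t\to+\infty}\ \sup_{0\leq s\leq\epsilon t^{2/3}}\|\tau_{bs}\Gamma_t-\Gamma_t\|_1\leq C\epsilon^{3/5}.
  \end{equation*}
\end{lem}
\begin{proof}
  We compare both $\Gamma_t$ and $\tau_{bs}\Gamma_t$ with $\Gamma_{t+s}$.

  \sk
  {\bf Step 1.} Let $\omega_t(z):=\|P_t^*\delta_{(z,0)}-\Gamma_t\|_1$. These functions are uniformly Lipschitz continuous for $t\geq1$, so by Proposition~\ref{prop:lin} they tend to $0$ locally uniformly. The Markov property at time $s$ and~\eqref{eq:transl} give
  \begin{equation*}
    \|\Gamma_{t+s}-\Gamma_t\|_1\leq\Exp_0\left[2\wedge\frac{C|Y_s|}{\sqrt t}\right]+\Exp_0[\omega_t(Z_s)].
  \end{equation*}
  The families $(Z_s)_{s \geq 0}$ and $(Y_s/(1+s)^{2/3})_{s \geq 0}$ are tight, the latter by Lemma~\ref{lem:weak}. For $s\leq t^{2/3}$, we have $s^{2/3}\leq t^{4/9}=o(\sqrt t)$. So the right-hand side tends to $0$ uniformly in $s\leq t^{2/3}$.

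  \sk
  {\bf Step 2.} Let $\varphi\in\Cb(\R^2)$ with $|\varphi|\leq1$. The function $v(t,z,y):=P_t\varphi(z,y-bt)$ is bounded by $1$. Since $f'(1)=(0,b)$, it solves
  \begin{equation*}
    \partial_tv=A(U):\nabla^2v+\big(f'(U)-f'(1)\big)\cdot\nabla v.
  \end{equation*}
  Rescale space by $R\geq1$ and time by $R^2$. The coefficients become $A(U(R\xi))$ and $R(f'(U(R\xi))-f'(1))$. By~\eqref{eq:tails}, they are bounded in $C^1([1/2,2])$ uniformly in $R$. The interior Schauder estimate then gives $|\partial_tv(t,R,y)|\leq C/R^2$ for all $t\geq R^2$ and $y\in\R$. Consequently, the function
  \begin{equation*}
    h(t,z,y):=P_{t+s}\varphi(z,y)-P_t\varphi(z,y+bs)
  \end{equation*}
  satisfies $|h(t,R,y)|\leq Cs/R^2$ for $t\geq R^2$.

  Now $|h|\leq2$ and $\partial_th=\cL h$, so that $h(t-r,X_r)$, $r\in[0,t]$, is a martingale. We stop it at $T_R\wedge(t/2)$. If $t\geq2R^2$, then by~\eqref{eq:hit},
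  \begin{equation*}
    |\langle\Gamma_{t+s}-\tau_{bs}\Gamma_t,\varphi\rangle|=|h(t,0,0)|\leq\frac{Cs}{R^2}+2\Pr(T_R>t/2)\leq C\left(\frac s{R^2}+\frac{R^3}t\right).
  \end{equation*}
  For large $t$, we may take $R=\epsilon^{1/5}t^{1/3}$. This gives $\|\Gamma_{t+s}-\tau_{bs}\Gamma_t\|_1\leq C\epsilon^{3/5}$ for all $s\leq\epsilon t^{2/3}$, and the lemma follows from Step~1.
\end{proof}

\end{document}
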